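\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\R}{{\mathbb R}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\half}{\frac{1}{2}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Def}{Definition}[section]

\begin{document}
\title[Dispersion of finite energy Yang-Mills fields]{Dispersion and global space-time bounds for finite energy solutions of the (3+1)-dimensional Yang-Mills equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finite energy solution of the Yang-Mills equations on $\R^{1+3}$ disperses. Modulo gauge it becomes flat on balls of fixed radius, uniformly in the position of the ball. Its curvature, smoothed by the covariant heat semigroup, satisfies global estimates of Strichartz type which are polynomial in the energy. No smallness, symmetry or weighted decay of the data is assumed. The proof combines an interaction Morawetz estimate for the local invariant mass, obtained by an induction with Lorentz boosts, with a Cauchy-Riemann structure of the constraint equations for almost null fields.
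\end{abstract}
\maketitle

\section{Introduction and main results}
\noindent Let $G$ be a compact Lie group and $\langle\cdot,\cdot\rangle$ an invariant inner product on its Lie algebra $\g$. We study the Yang-Mills equations
\begin{equation}
\label{YM}
D^{\mu}F_{\mu\nu}=0
\end{equation}
for a connection $A_\mu:\R^{1+3}\to\g$, where
$$ F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu]\, ,\qquad D_\mu=\partial_\mu+[A_\mu,\,\cdot\,]\, . $$
Points are written $z=(t,x)$, the metric has signature $(-,+,+,+)$, and we sum over repeated indices $\mu,\nu\in\{0,\dots,3\}$ and $j,k\in\{1,2,3\}$. The electric field $E_j=F_{j0}$ and the magnetic field $B=(F_{23},F_{31},F_{12})$ satisfy the constraints
\begin{equation}
\label{constraints}
D_jE_j=0\, ,\qquad D_jB_j=0\, ,
\end{equation}
and the energy
$$ \En=\half\int_{\R^3}\big(|E|^2+|B|^2\big)\,dx $$
is conserved. The equations are invariant under the gauge transformations $A\to A^g=gAg^{-1}-(dg)g^{-1}$. They are also invariant under the scaling $A(z)\to\lambda A(\lambda z)$, which multiplies $\En$ by $\lambda$.

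Global existence for large regular data is due to Eardley and Moncrief \cite{EM}. Klainerman and Machedon \cite{KM} extended it to the energy space. A second proof of their theorem was given by Oh \cite{O}, and Selberg and Tesfahun \cite{ST} developed the local finite energy theory in Lorenz gauge. None of these results says how the solution behaves for large times.

Decay is known for data with additional decay at spatial infinity. We mention Choquet-Bruhat and Christodoulou \cite{CC} and Shu \cite{Sh} for small data, and Taujanskas \cite{Ta} and Wei, Yang and Yu \cite{WYY} for large data. These authors use either the conformal compactification or weighted energies.

Much less is known if only the energy is finite. Coleman \cite{C1} and Coleman and Smarr \cite{CS} excluded non-radiating lumps. Glassey and Strauss \cite{GS} proved that the energy in a fixed bounded region tends to zero for every finite energy solution, which is the result closest to ours. It does not exclude a lump which wanders along a curved path, or travels near the light cone, or forms again and again at different places. In four space dimensions the energy is scale invariant, and the asymptotic behaviour was analysed by Oh and Tataru \cite{OT}. In three dimensions it has, to our knowledge, remained open whether all finite energy solutions disperse, and no translation invariant space-time estimate was available for them.

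For the Schr\"odinger equation such estimates come from the interaction Morawetz inequality of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Truncated interaction functionals were applied to the quintic wave equation by Dodson \cite{D} and by Dodson and Looi \cite{DL}. Serre \cite{Se} obtained space-time bounds for all divergence-free tensors which are positive semidefinite. The energy-momentum tensor of a gauge field does not have this property, since there is tension along the field lines.

We show that all finite energy Yang-Mills fields disperse, and we give quantitative bounds. Our substitute for positivity is Lorentz invariance. Around any point, the Morawetz estimate forces the field to be almost null at all but boundedly many scales. Where it is almost null, a Lorentz boost lowers its energy, and this closes an induction. The Morawetz multiplier \cite{M} is used in the space-time form introduced by Nakanishi \cite{N}. Induction on the energy and the counting of nested scales go back to Bourgain \cite{B}, see also Tao \cite{T}. Lorentz transformations were used in an induction on scales by Wolff \cite{Wo}, and to lower the energy by Kenig and Merle \cite{KeM}.

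By a \emph{finite energy solution} we mean a smooth solution of (\ref{YM}) on $\R^{1+3}$ with $\En<\infty$, or a limit of such solutions in the sense that for every $t$
\begin{equation}
\label{limit}
A^{(n)}_j(t)\to A_j(t)\ \mbox{ in } H^1_{loc}(\R^3)\, ,\qquad F^{(n)}(t)\to F(t)\ \mbox{ in } L^2(\R^3)\, .
\end{equation}
The global $H^1$ solutions of \cite{O} are limits of this kind.

Since $F(t)$ is merely square integrable, it has to be smoothed before other norms can be taken. Let $\Delta_A=D_jD_j$ be the covariant Laplacian of the spatial connection at time $t$, defined by the closure of the form $\|D\phi\|_{L^2}^2$ on $C_0^\infty(\R^3,\g)$. Here $D=(D_1,D_2,D_3)$. We apply $e^{s\Delta_A}$ to each component of $F(t)$. The function $|e^{s\Delta_A}F|$ is gauge invariant, and it measures the part of the curvature with frequency $\lesssim s^{-1/2}$.

We write $U(x,\ell)$ for open balls in $\R^3$, $\BB(z,R)$ for open Euclidean balls in $\R^4$, and $|z|^2=t^2+|x|^2$. Constants depend at most on $\g$ and its inner product. \\[1em]
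We prove the following theorem.

\begin{theorem}
\label{Theorem1}
There is an absolute constant $q_1<\infty$ such that every finite energy solution of (\ref{YM}) has the following properties. \\
1. For all $s>0$ and $q_1\le q\le r\le\infty$,
\begin{equation}
\label{Str}
\|e^{s\Delta_A}F\|_{L^q_tL^r_x(\R^{1+3})}\le C\,s^{\frac{1}{2q}+\frac{3}{2r}-\frac34}\,\En^{\half}\,\big(1+s^{\half}\En\big)^{\frac{q_1}{q}}\, .
\end{equation}
2. For every $s_0>0$,
$$ \lim_{t\to\pm\infty}\ \sup_{0<s\le s_0}s^{\frac34}\|e^{s\Delta_A}F(t)\|_{L^\infty(\R^3)}=0\, . $$
3. For every $\ell>0$ and $1\le r<6$,
$$ \lim_{t\to\pm\infty}\ \sup_{x\in\R^3}\ \inf_{g}\ \|A^g(t)\|_{L^r(U(x,\ell))}=0\, , $$
where $A(t)$ is the spatial connection and $g$ ranges over $H^2(U(x,\ell),G)$.
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item For $s^{1/2}\En\le1$ the bound (\ref{Str}) is the Strichartz estimate of a free Maxwell field. It holds here on the whole time axis and for arbitrarily large energy. At larger scales the loss is polynomial.
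\item By part 3 no nontrivial profile can be extracted along any sequence $(t_n,x_n)$ with $|t_n|\to\infty$. Thus the solution contains no solitary wave, whatever its state of motion.
\item The exponent $q_1$ given by the proof is very large, whereas $q\ge4$ suffices for Maxwell's equations. We do not determine the best exponent, and we do not claim convergence to a free wave in the energy norm.
\end{enumerate}

Section 2 contains the two algebraic facts about almost null fields on which the argument rests. In section 3 we state the interaction Morawetz estimate (Theorem \ref{Theorem2}), which holds for a general class of tensors. The tools are collected in section 4. Theorem \ref{Theorem2} is proved in section 5 and Theorem \ref{Theorem1} in section 6.

\section{Null structure}
\noindent{\bf Null structure of the energy-momentum tensor.} \\
For a symmetric tensor field $T^{\mu\nu}$ we put $e=T^{00}$ and $p^j=T^{0j}$. For covectors $\xi,\xi'$ we put $T(\xi,\xi')=T^{\mu\nu}\xi_\mu\xi'_\nu$. We call $\xi$ positive if $\xi_0\ge|(\xi_1,\xi_2,\xi_3)|$.

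\begin{Def}
A smooth symmetric tensor field $T$ on $\R^{1+3}$ is admissible if
\begin{align}
\label{T1}
&\partial_\mu T^{\mu\nu}=0\, ,\\
\label{T2}
&T(\xi,\xi')\ge0\quad\mbox{for all positive }\xi,\xi'\, ,\\
\label{T3}
&T^{11}+T^{22}+T^{33}=e\, .
\end{align}
\end{Def}

So $T$ is conserved, satisfies the dominant energy condition and is traceless. If $\Lambda$ is an orthochronous Lorentz transformation, then $T_\Lambda(z):=\Lambda\,T(\Lambda^{-1}z)\Lambda^t$ is admissible as well. For a unit vector $\omega\in\R^3$ let $\xi_\pm=(1,\pm\omega)$. Applying (\ref{T2}) to $\xi_+$, $\xi_-$ and $(1,0)$ we get
\begin{equation}
\label{comp}
|p|\le e\, ,\qquad |T^{jk}\omega_j\omega_k|\le e\, .
\end{equation}

The energy-momentum tensor of a smooth solution of (\ref{YM}) is given by
$$ e=\half(|E|^2+|B|^2)\, ,\quad p^i=\epsilon_{ijk}\langle E_j,B_k\rangle\, ,\quad T^{jk}=e\,\delta_{jk}-\langle E_j,E_k\rangle-\langle B_j,B_k\rangle\, . $$
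It is conserved by (\ref{YM}) and the Bianchi identity. In an orthonormal basis of $\g$ it is a sum of Maxwell tensors, so that (\ref{T2}) and (\ref{T3}) hold. Hence it is admissible.

The quantity $e-p\cdot\omega\ge0$ vanishes if all the energy moves with the speed of light in the direction $\omega$. If it is small, a boost lowers the energy. More precisely, for $\lambda\ge1$ let $\Lambda=\Lambda(\omega,\lambda)$ be the boost which multiplies $t-\omega\cdot x$ by $\lambda$ and $t+\omega\cdot x$ by $\lambda^{-1}$. It has determinant $1$, and both $\Lambda$ and $\Lambda^{-1}$ have Euclidean operator norm $\lambda$. Put
$$ a=T(\xi_-,\xi_-)\, ,\qquad b=T(\xi_+,\xi_+)\, ,\qquad c=T(\xi_+,\xi_-)\, . $$
These numbers are nonnegative, $a+c=2(e-p\cdot\omega)$ and $a+2c+b=4e$. The new time function has the differential $\half(\lambda\xi_-+\lambda^{-1}\xi_+)$. The energy density of $T_\Lambda$ therefore satisfies
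\begin{equation}
\label{boost}
e_\Lambda(\Lambda z)=\frac14\big(\lambda^2a+2c+\lambda^{-2}b\big)\le\lambda^2(e-p\cdot\omega)(z)+\lambda^{-2}e(z)\, .
\end{equation}
\\
{\bf Null structure of the constraints.} \\
Let $\omega=(0,0,1)$, and define $\alpha_1=E_1-B_2$ and $\alpha_2=E_2+B_1$. Then
\begin{equation}
\label{defect}
2(e-p\cdot\omega)=|\alpha_1|^2+|\alpha_2|^2+|E_3|^2+|B_3|^2\, .
\end{equation}
The two components which do not appear here are combined into the function $w=E_1+iE_2$ with values in the complexification of $\g$. We insert $B_1=\alpha_2-E_2$ and $B_2=E_1-\alpha_1$ into (\ref{constraints}) and find
$$ D_1E_1+D_2E_2=-D_3E_3\, ,\qquad D_1E_2-D_2E_1=D_1\alpha_2-D_2\alpha_1+D_3B_3\, . $$
This can be written as
\begin{equation}
\label{CR}
(D_1-iD_2)w=D_j\Gamma_j\, ,\qquad \Gamma=(i\alpha_2,\,-i\alpha_1,\,iB_3-E_3)\, ,
\end{equation}
and $|\Gamma|^2=2(e-p\cdot\omega)$. For an almost null field, $w$ thus almost solves a Cauchy-Riemann equation on the planes orthogonal to $\omega$. The curvature $B_3$ of these planes is small as well. Exactly null fields exist, for instance the plane waves of Coleman \cite{C2}, but (\ref{CR}) will show that they cannot have finite energy.

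\section{The interaction Morawetz estimate}
Let $T$ be admissible. The energy and the momentum contained in a ball are
$$ P^0=\int_{U(x,\ell)}e(t,y)\,dy\, ,\qquad \mathbf P=\int_{U(x,\ell)}p(t,y)\,dy\, . $$
We define the \emph{local invariant mass} $m(t,x,\ell)\ge0$ by
$$ m(t,x,\ell)^2=(P^0)^2-|\mathbf P|^2=\iint_{U(x,\ell)^2}\big(e(t,y)e(t,y')-p(t,y)\cdot p(t,y')\big)\,dy\,dy'\, . $$
It bounds the deviation from a null field. Indeed, if $\omega$ is a unit vector with $\mathbf P=|\mathbf P|\omega$, then
\begin{equation}
\label{mass}
\int_{U(x,\ell)}(e-p\cdot\omega)(t,y)\,dy=P^0-|\mathbf P|\le m(t,x,\ell)\, .
\end{equation}

\begin{theorem}
\label{Theorem2}
There are absolute constants $q_0\ge1$ and $C$ with the following property. If $T$ is admissible and $\int e(t,x)\,dx\le\En$ for all $t$, then for every $\ell>0$
\begin{align}
\label{IM1}
\int_{\R^{1+3}}m(t,x,\ell)^{q_0}\,dx\,dt&\le C\,\ell^4\,\En^{q_0}\, ,\\
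\label{IM2}
\int_{\R}\sup_xm(t,x,\ell)^{q_0}\,dt&\le C\,\ell\,\En^{q_0}\, ,\\
\label{IM3}
\lim_{t\to\pm\infty}\sup_xm(t,x,\ell)&=0\, .
\end{align}
\end{theorem}

The mass cannot be replaced by the local energy in this generality, since a parallel beam of null dust is admissible and never spreads.

\section{Preliminaries}
In the first three lemmas $T$ is admissible. A \emph{slice} is a bounded Borel subset $S$ of a spacelike hyperplane $\{t=t_0+\beta\cdot x\}$, $|\beta|<1$. The flux of $T$ through $S$ is
$$ P^\mu(S)=\int_S\big(T^{\mu0}-\beta_jT^{\mu j}\big)\,dx\, . $$
By (\ref{T2}) it is a future directed causal vector or zero. It transforms as a vector under Lorentz transformations. Consequently its Minkowski length $m(S)$ is Lorentz invariant, and $0\le m(S)\le P^0(S)$. We measure local energy by
$$ W(z,R)=\sup\{P^0(S):\ S\subset\BB(z,R)\mbox{ a slice}\}\, . $$
This quantity increases with the ball. Using horizontal slices we see that
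\begin{equation}
\label{W1}
\int_{\BB(z,R)}e\le2R\,W(z,R)\, .
\end{equation}

\begin{lemma}
\label{LemmaW}
We have $W(z,R)\le R^{-1}\int_{\BB(z,5R)}e$.
\end{lemma}
\begin{proof}
Let $z=0$, and let $S\subset\BB(0,R)$ lie in $\{t=t_0+\beta\cdot x\}$. For $-2R<\tau<-R$ we integrate $\partial_te+\operatorname{div}p=0$ over the bounded convex set
$$ \{\tau<t<t_0+\beta\cdot x\, ,\ |x|<2R-t\}\, . $$
By (\ref{comp}) the outward flux densities on the upper face and on the conical part of the boundary are nonnegative. The upper face contains $S$. Hence $P^0(S)\le\int_{|x|<4R}e(\tau,x)\,dx$. It remains to average over $\tau$.
\end{proof}

\begin{lemma}
\label{LemmaMon}
If $\ell'\ge\ell+|t-t'|+|x-x'|$, then $m(t,x,\ell)\le m(t',x',\ell')$.
\end{lemma}
\begin{proof}
For positive $\xi$ the current $T^{\mu\nu}\xi_\nu$ is conserved and causal. The energy inequality in a truncated light cone shows that $\xi_\mu P^\mu$ is not larger for the first ball than for the second. The mass is the infimum of $\xi_\mu P^\mu$ over all positive $\xi$ of Minkowski length one.
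\end{proof}

Next we need a scale invariant Morawetz estimate. For $z=(t,x)\ne0$ let
$$ v(z)=\frac{2tx}{|z|^2}\, ,\qquad\mbox{so that}\quad |v(z)|\le1\, ,\quad|\nabla_zv(z)|\le\frac{C}{|z|}\, . $$
For $o\in\R^4$ we put $h_o(z)=e(z)-p(z)\cdot v(z-o)$, which is nonnegative.

\begin{lemma}
\label{LemmaMor}
For all $o\in\R^4$ and $R>0$,
$$ \int_{\BB(o,R)}\frac{h_o(z)}{|z-o|}\,dz\le C\,W(o,2R)\, . $$
\end{lemma}
\begin{proof}
Let $o=0$. By (\ref{T3}) and (\ref{comp})
$$ |z|\,T^{\mu\nu}\partial_\mu\partial_\nu|z|=2e-\frac{t^2e+2t\,x\cdot p+T^{jk}x^jx^k}{|z|^2}\ge e-p\cdot v(z)\, . $$
Choose $\chi\in C_0^\infty(\BB(0,2R))$ with $\chi\ge0$, $\chi=1$ on $\BB(0,R)$ and $|\nabla_z\chi|\le C/R$. The functions $\chi\,\partial_\nu|z|$ belong to $W^{1,1}(\R^4)$, so (\ref{T1}) gives $\int T^{\mu\nu}\partial_\mu(\chi\,\partial_\nu|z|)\,dz=0$. The term in which the derivative falls on $\chi$ is bounded by $CR^{-1}\int_{\BB(0,2R)}e$. Now use (\ref{W1}).
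\end{proof}

The following lemma turns information about the dyadic shells
$$ \mathcal A_k(o)=\{z:\ 2^k\le|z-o|<2^{k+1}\}\, ,\qquad k\in\mathbb Z\, , $$
around every point $o$ into a global bound.

\begin{lemma}
\label{LemmaCount}
Let $n\in\mathbb N$ and $N=2\cdot16^{4n}$. Let $\mu$ be a finite Borel measure on $\R^4$. Let $\mathcal R\subset\R^4\times\R^4$ be a Borel set such that every section $\mathcal R_o=\{z:(o,z)\in\mathcal R\}$ is a union of at most $n$ shells $\mathcal A_k(o)$. If $\mu(\R^4\setminus\mathcal R_o)\le M$ for $\mu$-almost every $o$, then $\mu(\R^4)\le N^2M$.
\end{lemma}
\begin{proof}
We first show that for any points $z_1,\dots,z_N$ there are indices $i\ne j$ with $z_j\notin\mathcal R_{z_i}$. This is clear if two of the points coincide. Otherwise they form a set $S_0$ with $N$ elements. A set of diameter $\delta$ can be divided into $16^4$ parts of diameter at most $\delta/8$. Keeping the largest part at each step, we find $S_0\supset S_1\supset\dots\supset S_n$, where $S_n$ has at least two elements and the diameters satisfy $0<\delta_{l+1}\le\delta_l/8$. Fix $o\in S_n$. Each $S_l$ contains a point whose distance from $o$ lies in $[\delta_l/2,\delta_l]$. These $n+1$ points belong to different shells around $o$, so one of them is not in $\mathcal R_o$.

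We integrate the resulting inequality $1\le\sum_{i\ne j}1_{\{z_j\notin\mathcal R_{z_i}\}}$ with respect to $\mu^{\otimes N}$. This gives $\mu(\R^4)^N\le N^2M\mu(\R^4)^{N-1}$.
\end{proof}

Finally we recall two known results. The first is the domination of the covariant heat semigroup by the scalar one, a consequence of Kato's inequality \cite{HSU}.

\begin{prop}
\label{Kato}
For a smooth connection on $\R^3$ the operator $e^{s\Delta_A}$ has a smooth kernel $K_s(y,x)\in\operatorname{End}(\g)$ whose norm is at most $(4\pi s)^{-3/2}e^{-|x-y|^2/4s}$.
\end{prop}

The second is due to Uhlenbeck \cite{U}. See \cite{We}, Theorems A and B, for manifolds with boundary.

\begin{prop}
\label{Uhl}
Let $U\subset\R^3$ be a ball. A sequence of $H^1$ connections on $U$ whose curvatures are bounded in $L^2$ has a subsequence which, after gauge transformations in $H^2(U,G)$, converges weakly in $H^1(U)$. A flat $H^1$ connection on $U$ is transformed to zero by some $g\in H^2(U,G)$.
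\end{prop}

\section{Proof of Theorem \ref{Theorem2}}
\begin{proof}
All constants in this section are absolute. For $o\in\R^4$ and $k\in\mathbb Z$ let
$$ H_k(o)=\int_{2^{k-1}\le|z-o|\le2^{k+2}}\frac{h_o(z)}{|z-o|}\,dz\, . $$
We write $W_\Lambda$ for the local energy of $T_\Lambda$. \\[0.5em]
{\bf Claim 1:} Let $r=2^k$, $z_1\in\mathcal A_k(o)$ and $\lambda\ge4$. Then there is a boost $\Lambda=\Lambda(\omega,\lambda)$ such that
$$ W_\Lambda(\Lambda z_1,20r\lambda^{-5})\le C\big(\lambda^7H_k(o)+\lambda^{-1}W(o,4r)\big)\, . $$
{\bf Proof:} Let $v_1=v(z_1-o)$ and choose a unit vector $\omega$ with $v_1=|v_1|\omega$. We have
$$ e-p\cdot\omega\le2(e-p\cdot v_1)\, . $$
Indeed, if $p\cdot\omega\ge0$ this holds even without the factor $2$. If $p\cdot\omega<0$, the left hand side is at most $2e$ and the right hand side at least $2e$.

The ball $\mathcal U=\BB(z_1,100r\lambda^{-4})$ lies in $\{r/2\le|z-o|<4r\}$, and on $\mathcal U$ we have $|v(z-o)-v_1|\le C\lambda^{-4}$. Thus (\ref{boost}) implies
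$$ e_\Lambda(\Lambda z)\le2\lambda^2h_o(z)+C\lambda^{-2}e(z)\qquad\mbox{for }z\in\mathcal U\, . $$
Moreover $\int_{\mathcal U}h_o\le4rH_k(o)$, and $\int_{\mathcal U}e\le Cr\lambda^{-4}W(o,4r)$ by (\ref{W1}). Since $\BB(\Lambda z_1,100r\lambda^{-5})\subset\Lambda\,\mathcal U$, Lemma \ref{LemmaW} applied to $T_\Lambda$ gives
$$ W_\Lambda(\Lambda z_1,20r\lambda^{-5})\le\frac{C\lambda^5}{r}\Big(\lambda^2rH_k(o)+\lambda^{-6}r\,W(o,4r)\Big)\, . $$
This is the claim. \\[0.5em]
Because the frame changes during the induction, we prove a local estimate for arbitrary slices. \\[0.5em]
{\bf Claim 2:} There are $q_0\ge1$ and $C$ such that for every admissible $T$, every slice $S\subset\BB(0,d)$, every $z_0\in\R^4$ and every $\rho\ge d$
$$ \int_{\BB(z_0,\rho)}m(z+S)^{q_0}\,dz\le C\,d^4\,W(z_0,20\rho)^{q_0}\, . $$
{\bf Proof:} Let $q\ge36$ and $L\ge1$. Denote by $Q$ the best constant in this inequality with exponent $q$, among all $T,S,d,z_0,\rho$ with $d\le\rho\le Ld$. For $z\in\BB(z_0,\rho)$ we have
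\begin{equation}
\label{trivial}
m(z+S)\le W:=W(z_0,20\rho)\, .
\end{equation}
Hence $Q\le CL^4<\infty$. We shall bound $Q$ independently of $L$, if $q$ is large. The constants below depend neither on $q$ nor on $L$.

Fix $T,S,d,z_0,\rho$ as above. We may assume $W>0$. Let $\mu$ be the measure with density $m(z+S)^q$ on $\BB(z_0,\rho)$ and density zero elsewhere. Let $o\in\BB(z_0,\rho)$. Only shells $\mathcal A_k(o)$ with $2^k<2\rho$ carry $\mu$-measure, and we consider only such $k$. Lemma \ref{LemmaMor} with $R=8\rho$ shows that
\begin{equation}
\label{sumH}
\sum_kH_k(o)\le C_1W\, .
\end{equation}
We define
$$ \lambda_k=\min\Big\{\big(W/H_k(o)\big)^{\frac18},\ \big(2^k/d\big)^{\frac16}\Big\}\, , $$
where the first entry is omitted if $H_k(o)=0$. Suppose that $\lambda_k\ge4$. By Claim 1, for every $z_1\in\mathcal A_k(o)$ there is a boost $\Lambda$ with parameter $\lambda_k$ such that
\begin{equation}
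\label{gain}
W_\Lambda(\Lambda z_1,20\rho')\le C_2W/\lambda_k\, ,\qquad\mbox{where }\ \rho'=2^k\lambda_k^{-5}\, .
\end{equation}
We put $\lambda_*=\max(4,2C_2)$ and distinguish three kinds of shells. \\
a. The shells with $2^k<\lambda_*^6d$ are contained in $\BB(o,2\lambda_*^6d)$. By (\ref{trivial}) their total measure is at most $Cd^4W^q$. \\
b. The shells with $2^k\ge\lambda_*^6d$ and $H_k(o)>\lambda_*^{-8}W$ are exceptional. By (\ref{sumH}) there are at most $n:=\lceil C_1\lambda_*^8\rceil$ of them. Let $\mathcal R_o$ be their union, and let $\mathcal R_o$ be empty for $o\notin\BB(z_0,\rho)$. This defines a Borel set $\mathcal R$, because $H_k$ is continuous. \\
c. For each remaining shell we have $\lambda:=\lambda_k\ge\lambda_*$. We cover $\mathcal A_k(o)$ by at most $C\lambda^{24}$ balls $\BB(z_1,2^k\lambda^{-6})$ with $z_1\in\mathcal A_k(o)$. For each of them take the boost $\Lambda$ from (\ref{gain}). It preserves volume and mass. It maps the ball into $\BB(\Lambda z_1,\rho')$ and the slice $S$ into $\BB(0,d')$, where $d'=\lambda d$. By the definition of $\lambda_k$,
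$$ 1\le\frac{\rho'}{d'}=\frac{2^k}{\lambda^6d}\le\frac{2\rho}{\lambda^6d}\le L\, . $$
Thus the definition of $Q$ applies to $T_\Lambda$ and $\Lambda S$. Together with (\ref{gain}) it yields
\begin{align*}
\mu(\mathcal A_k(o))&\le C\lambda^{24}\,Q\,(\lambda d)^4\,(C_2W/\lambda)^q\\
&=CC_2^{36}\,(C_2/\lambda)^{q-36}\,\lambda^{-8}\,Q\,d^4W^q\le C\,2^{-q}\lambda_k^{-8}\,Q\,d^4W^q\, .
\end{align*}
These bounds can be summed, since (\ref{sumH}) gives
$$ \sum_{2^k\ge d}\lambda_k^{-8}\le\sum_k\frac{H_k(o)}{W}+\sum_{2^k\ge d}\Big(\frac{d}{2^k}\Big)^{\frac43}\le C\, . $$

From a. and c. we get $\mu(\R^4\setminus\mathcal R_o)\le C(1+2^{-q}Q)\,d^4W^q$ for all $o\in\BB(z_0,\rho)$. The number $n$ is absolute. Lemma \ref{LemmaCount} therefore gives $\mu(\R^4)\le C_3(1+2^{-q}Q)\,d^4W^q$ with an absolute constant $C_3$. Taking the supremum over $T,S,d,z_0,\rho$ we arrive at
$$ Q\le C_3(1+2^{-q}Q)\, . $$
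We fix $q=q_0\ge36$ such that $C_32^{-q_0}\le\half$. Since $Q$ is finite, it follows that $Q\le2C_3$ for every $L$. Claim 2 is proved. \\[0.5em]
Now assume $\int e(t,x)\,dx\le\En$ for all $t$. Lemma \ref{LemmaW} gives $W(z,R)\le10\,\En$ for all balls. We apply Claim 2 with $S=\{0\}\times U(0,\ell)$ and $d=\ell$, and let $\rho\to\infty$. This proves (\ref{IM1}). By Lemma \ref{LemmaMon}
$$ \sup_xm(t,x,\ell)^{q_0}\le C\ell^{-4}\int_{t-\ell}^{t+\ell}\int_{\R^3}m(t',x',3\ell)^{q_0}\,dx'\,dt'\, . $$
Hence (\ref{IM2}) and (\ref{IM3}) follow from (\ref{IM1}) with radius $3\ell$.
\end{proof}

\section{Proof of Theorem \ref{Theorem1}}
Theorem \ref{Theorem2} says that the field is almost null on most large balls. We have to deduce that its low frequency part is small there. This is done at a fixed time by means of (\ref{CR}). In Claims 1 and 2 the solution is smooth. \\[0.5em]
{\bf Claim 1:} Fix a time, a unit vector $\omega$ and $R\ge2$, and let
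$$ \varepsilon^2=\int_{U(0,2R)}(e-p\cdot\omega)\,dy\, . $$
Let $\psi:\R^3\to\g$ be smooth with $|\psi(y)|\le e^{-|y|^2/4}$ and $\|D\psi\|_{L^2}\le1$. Then
\begin{equation}
\label{test}
\Big|\int\langle F_{\mu\nu},\psi\rangle\,dy\Big|\le C(1+\En)^{\half}\big(R^{-\half}\En^{\half}+R^3\varepsilon\big)\, .
\end{equation}
{\bf Proof:} After a rotation we may assume $\omega=(0,0,1)$. We write $y=(\zeta,y_3)$ with $\zeta\in\R^2=\mathbb C$, and $Z_\rho=\{|\zeta|<\rho,\ |y_3|<\rho\}$. Note that $Z_R\subset U(0,2R)$. By (\ref{defect}) the integrals of $\alpha_1,\alpha_2,E_3,B_3$ against $\psi$ are bounded by $C\varepsilon+CR^{-1}\En^{1/2}$. So it suffices to estimate $\int\langle w,\psi\rangle\,dy$, where the inner product is extended to a complex bilinear form. \\
a. \emph{Choice of gauge.} The claim is gauge invariant. Let $\eta\in\R^2$, $|\eta|<1$. We use parallel transport first along the line $\zeta=\eta$, and then along the rays issuing from this line in each plane $y_3=\mbox{const}$. This produces a smooth gauge on $\R^3$ in which
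$$ A_3(\eta,y_3)=0\, ,\qquad(\zeta-\eta)\cdot A'(\zeta,y_3)=0\, ,\qquad\mbox{where }A'=(A_1,A_2)\, . $$
With $\zeta_\tau=\eta+\tau(\zeta-\eta)$ and summation over $l=1,2$, the usual formulas for a radial gauge read
\begin{align*}
A_j(\zeta,y_3)&=\int_0^1\tau\,(\zeta-\eta)^lF_{lj}(\zeta_\tau,y_3)\,d\tau\qquad(j=1,2)\, ,\\
A_3(\zeta,y_3)&=\int_0^1(\zeta-\eta)^lF_{l3}(\zeta_\tau,y_3)\,d\tau\, .
\end{align*}
For a function $f\ge0$ let $I_\eta f(\zeta,y_3)=|\zeta-\eta|\int_0^1f(\zeta_\tau,y_3)\,d\tau$. Then $|A'|\le CI_\eta|B_3|$ and $|A|\le CI_\eta|B|$, and the functions $|B_3|$ and $|B|$ do not depend on the gauge. For $\rho\ge1$ we have
$$ \int_{|\eta|<1}\|I_\eta f\|_{L^2(Z_\rho)}^2\,d\eta\le C\rho^4\|f\|_{L^2(Z_\rho)}^2\, . $$
To see this, apply Cauchy-Schwarz in $\tau$ and take $\zeta_\tau$ as a new variable, in place of $\zeta$ if $\tau\ge\half$ and in place of $\eta$ if $\tau<\half$. We now apply Chebyshev's inequality to the two functions
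$$ \eta\mapsto\big\|I_\eta|B_3|\big\|^2_{L^2(Z_R)}\qquad\mbox{and}\qquad\eta\mapsto\sum_{i\ge0}2^{-5i}\big\|I_\eta|B|\big\|^2_{L^2(Z_{2^i})}\, . $$
In view of (\ref{defect}) it provides an $\eta$ for which
\begin{equation}
\label{gauge}
\|A'\|_{L^2(Z_R)}\le CR^2\varepsilon\, ,\qquad\|A\|_{L^2(Z_\rho)}\le C\rho^{\frac52}\En^{\half}\quad\mbox{for all }\rho\ge1\, .
\end{equation}
From now on we work in this gauge. \\
b. \emph{Smoothing of $\psi$.} The Gaussian bound and (\ref{gauge}) imply
$$ \|\nabla\psi\|_{L^2}\le1+C\big\||A|\,|\psi|\big\|_{L^2}\le C(1+\En)^{\half}\, . $$
Let $\widetilde\psi$ be a standard mollification of $\psi$ at the scale $R^{-1/2}$. Then
$$ \|\psi-\widetilde\psi\|_{L^2}\le CR^{-\half}(1+\En)^{\half}\, ,\qquad|\widetilde\psi|+R^{-\half}|\nabla\widetilde\psi|\le Ce^{-|y|^2/8}\, . $$
Choose $\chi\in C_0^\infty(Z_R)$ with $0\le\chi\le1$, $\chi=1$ on $Z_{R/2}$ and $|\nabla\chi|\le C/R$. Since $\|w\|_{L^2}^2\le2\En$, we obtain
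\begin{equation}
\label{moll}
\Big|\int\langle w,\psi-\chi\widetilde\psi\rangle\,dy\Big|\le CR^{-\half}(1+\En)^{\half}\En^{\half}\, .
\end{equation}
c. \emph{The Cauchy-Riemann equation.} Let $\Phi$ be the convolution of $\widetilde\psi$ with $(2\pi\overline\zeta)^{-1}$ in the variable $\zeta$. Then $(\partial_1-i\partial_2)\Phi=\widetilde\psi$ and
$$ |\Phi|+R^{-\half}|\nabla\Phi|\le C(1+|\zeta|)^{-1}e^{-y_3^2/8}\, . $$
In particular $\|\Phi\|_{L^\infty}\le C$, $\|\Phi\|_{L^2(Z_R)}\le CR^{1/2}$ and $\|\nabla(\chi\Phi)\|_{L^2}\le CR$. We test (\ref{CR}) with $\chi\Phi$ and integrate by parts on both sides. The result is
$$ \int\Big\langle w,\ \chi\widetilde\psi+(\partial_1\chi-i\partial_2\chi)\Phi+[A_1-iA_2,\chi\Phi]\Big\rangle\,dy=\int\langle\Gamma_j,D_j(\chi\Phi)\rangle\,dy\, . $$
Using (\ref{gauge}) and $\|\Gamma\|_{L^2(Z_R)}\le C\varepsilon$ we conclude that
$$ \Big|\int\langle w,\chi\widetilde\psi\rangle\,dy\Big|\le C\En^{\half}\big(R^{-\half}+R^2\varepsilon\big)+C\varepsilon\big(R+R^{\frac52}\En^{\half}\big)\, . $$
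Together with (\ref{moll}) this proves (\ref{test}). \\[0.5em]
{\bf Claim 2:} There is a constant $C_0$ such that for all $(t,x)$, $s>0$ and $R\ge2$
\begin{equation}
\label{sup}
s^{\frac34}|e^{s\Delta_A}F(t,x)|\le C_0\En^{\half}
\end{equation}
and
\begin{equation}
\label{point}
s^{\frac34}|e^{s\Delta_A}F(t,x)|\le C_0\big(1+s^{\half}\En\big)^{\half}\Big(R^{-\half}\En^{\half}+R^3\,m\big(t,x,2Rs^{\half}\big)^{\half}\Big)\, .
\end{equation}
{\bf Proof:} The first bound follows from Prop. \ref{Kato} and Cauchy-Schwarz. For the second we may assume $x=0$, and by scaling $s=1$. For a unit vector $X\in\g$ let $\psi=K_1(\cdot,0)X$, so that
$$ \langle e^{\Delta_A}F_{\mu\nu}(t,0),X\rangle=\int\langle F_{\mu\nu},\psi\rangle\,dy\, . $$
By Prop. \ref{Kato} we have $|\psi(y)|\le e^{-|y|^2/4}$. Since $\psi=e^{\Delta_A/2}K_{1/2}(\cdot,0)X$, the spectral theorem gives $\|D\psi\|_{L^2}\le\|K_{1/2}(\cdot,0)X\|_{L^2}\le1$. We apply Claim 1 with the direction $\omega$ from (\ref{mass}), for which $\varepsilon^2\le m(t,0,2R)$. \\[0.5em]
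{\bf Claim 3:} The conclusions of Theorem \ref{Theorem2} hold for every finite energy solution, and so do (\ref{sup}) and (\ref{point}) for every $t$ and almost every $x$. \\
{\bf Proof:} Only the limits (\ref{limit}) have to be considered. The energies converge, and the local masses converge pointwise. Thus Lemma \ref{LemmaMon} persists, (\ref{IM1}) follows by Fatou's lemma, and (\ref{IM2}) and (\ref{IM3}) follow as before.

It remains to check that $e^{s\Delta_{A^{(n)}}}\to e^{s\Delta_A}$ strongly in $L^2$ at a fixed time. Let $f\in L^2$ and $u_n=(1-\Delta_{A^{(n)}})^{-1}f$. Then
\begin{equation}
\label{res}
\|u_n\|_{L^2}^2+\|D^{(n)}u_n\|_{L^2}^2=\int\langle f,u_n\rangle\,dx\, .
\end{equation}
Since $A^{(n)}\to A$ in $L^6_{loc}$, every weak limit point of $(u_n,D^{(n)}u_n)$ has the form $(u,Du)$, where $u-D_jD_ju=f$ in the sense of distributions. From $u,Du\in L^2$ and $A\in L^6_{loc}$ we get successively $\nabla u\in L^{3/2}_{loc}$, $u\in L^3_{loc}$ and $u\in H^1_{loc}$. Cutting off and mollifying then shows that $u$ lies in the form domain. Hence $u=(1-\Delta_A)^{-1}f$. By (\ref{res}) the norms converge, so that $u_n\to u$ in $L^2$. Strong convergence of the resolvents implies strong convergence of the semigroups. \\[0.5em]
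We can now prove the three statements of the theorem. We may assume $\En>0$. \\[0.5em]
{\bf Proof of part 1:} The estimate (\ref{Str}) is scale invariant, so we take $s=1$. Let $f=\En^{-1/2}|e^{\Delta_A}F|$ and $M=C_0(1+\En)^{1/2}$. By (\ref{sup}) we have $f\le C_0$, which settles the case $q=\infty$. For $0<\sigma\le C_0$ we use (\ref{point}) with $R=(2M/\sigma)^2\ge4$. It shows that
$$ f(t,x)>\sigma\qquad\Longrightarrow\qquad m(t,x,2R)>R^{-7}\En\, . $$
Put $N_0=14q_0+8$. By (\ref{IM1}), (\ref{IM2}) and Chebyshev's inequality
$$ \big|\{(t,x):f(t,x)>\sigma\}\big|+\big|\{t:\|f(t)\|_{L^\infty}>\sigma\}\big|\le CR^{4+7q_0}=C(2M/\sigma)^{N_0}\, . $$
Let $q\ge q_1:=N_0+1$. We multiply by $q\sigma^{q-1}$ and integrate over $0<\sigma\le C_0$. This gives
$$ \|f\|_{L^q_tL^q_x}^q+\|f\|_{L^q_tL^\infty_x}^q\le C\,q\,C_0^q\,(1+\En)^{\frac{N_0}{2}}\, . $$
Thus (\ref{Str}) holds for $r=q$ and $r=\infty$. The other values of $r$ follow by H\"older's inequality. \\[0.5em]
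{\bf Proof of part 2:} For $s\le s_0$ we have $m(t,x,2Rs^{1/2})\le m(t,x,2Rs_0^{1/2})$ by Lemma \ref{LemmaMon}. Hence (\ref{point}) and (\ref{IM3}) imply
$$ \limsup_{|t|\to\infty}\ \sup_{0<s\le s_0}s^{\frac34}\|e^{s\Delta_A}F(t)\|_{L^\infty}\le C_0\big(1+s_0^{\half}\En\big)^{\half}R^{-\half}\En^{\half} $$
for every $R\ge2$. Now let $R\to\infty$. \\[0.5em]
{\bf Proof of part 3:} Let $|t_n|\to\infty$ and $x_n\in\R^3$. It suffices to show that the infimum in part 3, taken at $(t_n,x_n)$, tends to zero along a subsequence. Let $U=U(0,\ell)$. By Prop. \ref{Uhl}, after passing to a subsequence, there are gauge transforms $a_n$ of $A(t_n,x_n+\cdot)$ on $U$ which converge weakly in $H^1(U)$ to a connection $a$. They converge strongly in $L^r(U)$ for all $r<6$. Consequently their magnetic fields $b_n$ converge in the sense of distributions to the magnetic field $b$ of $a$.

For compactly supported $\phi\in H^1(\R^3,\g)$ the spectral theorem gives $\|\phi-e^{s\Delta_A}\phi\|_{L^2}\le s^{1/2}\|D\phi\|_{L^2}$. Therefore
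$$ \Big|\int\langle B_j(t),\phi\rangle\,dx\Big|\le\|e^{s\Delta_A}F(t)\|_{L^\infty}\|\phi\|_{L^1}+Cs^{\half}\En^{\half}\|D\phi\|_{L^2}\, . $$
The integral and the two norms of $\phi$ are unchanged under a gauge transformation on a ball containing the support of $\phi$. So the same inequality holds for the components of $b_n$ and any fixed $\phi\in C_0^\infty(U,\g)$. The norms $\|\nabla\phi+[a_n,\phi]\|_{L^2}$ are bounded. We let $n\to\infty$, using part 2, and then $s\to0$. This shows that $b=0$.

By Prop. \ref{Uhl} there is $g\in H^2(U,G)$ with $a^g=0$. Then
$$ \|a_n^g\|_{L^r(U)}=\|a_n^g-a^g\|_{L^r(U)}=\|a_n-a\|_{L^r(U)}\to0\, , $$
which proves part 3 and with it Theorem \ref{Theorem1}. \qed

\end{document}
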